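\documentclass[11pt]{amsart}
\usepackage{a4wide,hyperref}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\let\al=\alpha
\let\e=\varepsilon
\let\la=\lambda
\let\f=\frac
\let\na=\nabla
\let\pa=\partial
\let\om=\omega
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\dv{\operatorname{div}}
\def\supp{\operatorname{supp}}
\def\R{\mathbb R}
\def\m{\mathfrak m}
\def\bu{\mathbf u}
\def\bw{\mathbf w}
\def\ba{\mathbf a}
\def\cL{\mathcal L}
\def\cD{\mathcal D}
\def\cN{\mathcal N}

\begin{document}
\title[Sobolev stability of supersonic boundary layers]{Sobolev stability of supersonic boundary layers in the zero-viscosity limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
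We justify the Prandtl expansion without analytic or Gevrey regularity near a class of steady shear layers of the 2-D compressible Navier-Stokes-Fourier equations with non-slip boundary condition. The layers have amplitude of order one, and the outer flow may have any Mach number $M>1$. Perturbations that are polynomially small in $H^2$ remain small on every finite time interval as the viscosity tends to zero. The threshold $M=1$ is sharp: under the same structural conditions with $M<1$, the linearized flow grows at a rate of at least the fourth root of the Reynolds number.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{The problem and related results}
This paper is concerned with a viscous, heat-conducting ideal gas in the half-plane $\R^2_+=\{y>0\}$, governed by
\begin{align}\label{NSF}
\left\{
\begin{aligned}
&\pa_t\rho^\e+\dv(\rho^\e\bu^\e)=0,\\
&\rho^\e(\pa_t+\bu^\e\cdot\na)\bu^\e+\gamma^{-1}\na(\rho^\e\theta^\e)=\e^2(\Delta\bu^\e+b\na\dv\bu^\e)+\mathbf f^\e,\\
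&\rho^\e(\pa_t+\bu^\e\cdot\na)\theta^\e+(\gamma-1)\rho^\e\theta^\e\dv\bu^\e=\e^2\gamma\big(\kappa\Delta\theta^\e+(\gamma-1)\Phi(\na\bu^\e)\big)+q^\e,\\
&\bu^\e|_{y=0}=0,\qquad\theta^\e|_{y=0}=T_w .
\end{aligned}
\right.
\end{align}
Here $\bu^\e=(u^\e,v^\e)$ and $\Phi(\na\bu)=\f12|\na\bu+\na\bu^{\top}|^2+(b-1)(\dv\bu)^2$. The constants $\gamma>1$, $b\ge0$, $\kappa>0$ are arbitrary, the Reynolds number is $\e^{-2}$, and the sound speed is $\sqrt{\theta^\e}$.

The uniform stream $(\rho,u,v,\theta)=(1,M,0,1)$ is an Euler flow with Mach number $M>0$. It is joined to the wall by the viscous and thermal boundary layer
\begin{align}\label{layer}
V_s^\e=\big(1/T,\,U,\,0,\,T\big)(y/\e),\qquad (U,T)(0)=(0,T_w),\quad (U,T)(\infty)=(M,1).
\end{align}
As usual in the stability theory of boundary layers, the layer is held steady by sources concentrated in it:
\[
\mathbf f^\e=-(U'',0)(y/\e),\qquad q^\e=-\gamma\big(\kappa T''+(\gamma-1)U'^2\big)(y/\e).
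\]
We ask whether a solution that starts close to $V^\e_s$ in a Sobolev space stays close to it for a time independent of $\e$.

For incompressible fluids, the Prandtl expansion holds for analytic data \cite{SC,WWZ1}, for data that are analytic near the wall \cite{Mae,KVW}, and for Gevrey perturbations of concave layers \cite{GMM1,GMM2,CWZ}. In Sobolev spaces it fails in general: perturbations of size $\e^N$, with $N$ arbitrarily large, can destroy it in a time that tends to zero \cite{Gre,GN,BG}. Concavity does not help, since concave profiles carry Tollmien-Schlichting waves, which grow like $e^{t/\sqrt\e}$ \cite{GGN}.

For compressible fluids, Wang, Wang and Zhang \cite{WWZ2} treated the expansion for the isentropic system with analytic data. Their work is the starting point of this paper. Tollmien-Schlichting waves were constructed for isentropic subsonic flows by Yang and Zhang \cite{YZ} and by Masmoudi, Wang, Wu and Zhang \cite{MWWZ1}. At high Mach number there are also inviscid acoustic instabilities, the Mack modes \cite{Mack,MWWZ2}. The positive results in Sobolev spaces for unsteady non-slip layers concern, for instance, the linearization at a flow without a layer \cite{XY}, symmetric flows \cite{LW}, or fluids stabilized by a magnetic field \cite{LXY}.

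The physical literature suggests that supersonic flow may be different. Lees \cite{Lees} predicted that the two-dimensional viscous instability can be suppressed completely at supersonic speed (in his case by cooling the wall). Smith's formal triple-deck analysis \cite{Smith} indicates that supersonic Tollmien-Schlichting waves must be oblique. These arguments concern particular families of modes. A stability theorem has to control all frequencies, including the acoustic ones.

We prove such a theorem. Let $U,T\in C^\infty([0,\infty))$ satisfy $U(0)=0$ and, for some $u_*>0$,
\begin{align}
&\begin{aligned}
&U'>0,\quad T'\le0,\quad |\pa_Y^j(U-M)|+|\pa_Y^j(T-1)|\le C_je^{-Y}\quad(j\ge0),\\
&e^YU'(Y)\to u_*,\quad e^YU''(Y)\to-u_*\quad\text{as }Y\to\infty,
\end{aligned}\label{H1}\\
&\,(U'/T)'<0,\qquad (M-U)^2<T\qquad\text{on }[0,\infty).\label{H2}
\end{align}
The first condition in \eqref{H2} excludes the generalized inflection points of Lees and Lin \cite{LL}. The second says that the layer is subsonic relative to the outer stream. For every $M>0$, these conditions hold for
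\[
U=M(1-e^{-Y}),\qquad T=1+(T_w-1)e^{-Y},\qquad T_w\ge1,\quad T_w>M^2.
\]
Let $S^\e(t)$ be the semigroup on $L^2(\R^2_+)$ of the linearization of \eqref{NSF} at $V^\e_s$, and write $V^\e=(\rho^\e,u^\e,v^\e,\theta^\e)$. Our main result is the following.

\begin{theorem}\label{thm:main}
Assume \eqref{H1}, \eqref{H2} and $M>1$. There exist $K,N,\e_0>0$ such that the following hold for $0<\e\le\e_0$.

{\rm(1)} For all $t\ge0$, $\|S^\e(t)\|_{L^2\to L^2}\le\e^{-N}e^{Kt}$.

{\rm(2)} Let $t_*>0$. If the initial data satisfy the boundary conditions in \eqref{NSF} and
\[
\|V^\e(0)-V_s^\e\|_{H^2}\le\e^{2N}e^{-Kt_*},
\]
then \eqref{NSF} has a unique strong solution on $[0,t_*]$, and
\[
\|V^\e(t)-V^\e_s\|_{H^2}\le\e^{-N}e^{Kt}\|V^\e(0)-V^\e_s\|_{H^2}.
\]
In particular, $V^\e=(1/T,U,0,T)(y/\e)+O(\e^N)$ in $L^2\cap L^\infty$, uniformly on $[0,t_*]$.
\end{theorem}

Thus instability in the sense of \cite{Gre} does not occur. To our knowledge, this is the first non-slip Prandtl layer of order-one amplitude in an ordinary Newtonian fluid that is proved to be dynamically stable, as $\e\to0$, under perturbations of finite regularity and without symmetry. The second result shows that the condition $M>1$ is what makes the difference.

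\begin{theorem}\label{thm:sub}
Assume \eqref{H1}, \eqref{H2} and $M<1$. There is $c_*>0$ such that, for all small $\e$ and all $t\ge0$,
\[
\|S^\e(t)\|_{L^2\to L^2}\ge e^{c_*t/\sqrt\e}.
\]
\end{theorem}

This is the counterpart of \cite{YZ,MWWZ1} for the full system with a strong thermal layer.

\begin{remark}
Theorem \ref{thm:main} concerns two-dimensional, polynomially small perturbations of the steady layer \eqref{layer}. It does not treat general $x$-dependent layers, and the exponent $N$ is not made explicit. The case $M=1$ is left open. Since \eqref{H2} forces $T_w>M^2$, the thermal layer is essential for the theorem.
\end{remark}

\subsection{Sketch of the proof}
In the stretched variables $(t,x,y)/\e$ we consider modes $e^{ik(x-ct)}$. We prove a polynomial resolvent bound when $k\Im c\ge K\e$. The argument is by contradiction and compactness, in the manner of the limiting absorption principle of \cite{WZZ}.\smallskip

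\underline{$\bullet$ Sound waves.} We test the equations with the Lagrangian displacement. This gives a viscous, heat-conducting form of the semicircle theorem of Howard and Eckart \cite{How,Eck}. Localized above the critical layer, the same identity fixes the sign of the acoustic flux. A Morawetz-type estimate then shows that sound is not trapped.\smallskip

\underline{$\bullet$ Vorticity.} We split the vorticity into an explicit wall layer, an explicit critical layer and a remainder bounded in $L^2$. The use of an artificial boundary condition and an Airy corrector follows \cite{CLWZ,GMM2}. Here vorticity and temperature are coupled at top order, so the critical layer is matrix-valued. The limit solves the inviscid equations, and \eqref{H2} rules it out unless $k\to0$ and $c\to0$.\smallskip

\underline{$\bullet$ The Tollmien-Schlichting regime.} When $k,c\to0$, we compute the wall pressure twice, once from the wall layer and once from the absence of incoming sound. A nonzero limit requires
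\[
i\m_0\Gamma-\f{kM^2}{U'(0)\sqrt{1-M^2}}=o(\m_0+k),
\]
where $\m_0>0$ and $\Gamma$ is built from the Airy function. We show that $\Gamma$ is a product of two numbers with positive real part, so it stays away from $(-\infty,0]$. For $M>1$ the square root equals $i\sqrt{M^2-1}$, and the two terms cannot cancel. For $M<1$ they do cancel, which gives Theorem \ref{thm:sub}.

\subsection{Organization and notations}
Section 2 states the resolvent estimate and makes the first reductions. Sections 3 and 4 treat the sound waves and the vorticity. Section 5 proves the resolvent estimate, and Section 6 proves the theorems.

We write $\|\cdot\|$ for the $L^2$ norm, and $C$, $c_*$ for large and small positive constants. From now on $(t,x,y)$ are the stretched variables, in which the viscosity is $\e$. We set $R=1/T$ and $Q=RU'$. By \eqref{H1} and \eqref{H2},
\[
R'\ge0,\qquad M-U\approx U'\approx Q\approx-Q'\approx e^{-y},\qquad \sup R(M-U)^2<1 .
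\]

\section{The resolvent problem and a Lagrangian identity}

\subsection{The linearized system}
We take the Fourier transform in $x$, so that $\na=(ik,\pa_y)$ and $\Delta=\pa_y^2-k^2$. A prime denotes $\pa_y$. For a perturbation $V=(\rho,u,v,\theta)$, put $\bw=(u,v,\theta)$, $G=|\na\bw|$ and
\[
p=\f{T\rho+R\theta}\gamma,\quad d=iku+v',\quad\om=u'-ikv,\quad h=\kappa\Delta\theta+2(\gamma-1)U'(u'+ikv).
\]
Let $\cL_k$ be the linearized operator, with domain $\{V\in L^2:\bw\in H^1_0,\ \cL_kV\in L^2\}$. With $D=\la+ikU$, the equation $(\la-\cL_k)V=-g\,(R',U',0,T')$ reads
\begin{align}\label{res}
\left\{
\begin{aligned}
&D\rho+Rd+R'(v+g)=0,\\
&RDu+Q(v+g)+ikp=\e(\Delta u+ikbd),\\
&RDv+p'=\e(\Delta v+bd'),\\
&RD\theta+RT'(v+g)+(\gamma-1)d=\e\gamma h .
\end{aligned}
\right.
\end{align}
The first and last equations are equivalent to
\begin{align}\label{ptheta}
Dp+d=\e h,\qquad RD\theta+RT'(v+g)-(\gamma-1)Dp=\e h .
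\end{align}

Write $\cL_kV=\cL_k^0V-v\,(R',U',0,T')$. In the inner product with weights $\big(\f{T^2}\gamma,R,R,\f{R^2}{\gamma(\gamma-1)}\big)$ the pressure terms cancel, and
\begin{align}\label{diss}
\Re\langle\cL_k^0V,V\rangle\le-c_*\e\|G\|^2+C\e\|V\|^2 .
\end{align}
Let $\sigma=\Re\la$. If $\sigma/\e$ is large, then $\la-\cL^0_k$ is invertible: eliminate $\rho$ and apply the Lax-Milgram lemma. Hence $\cL_k$ generates a semigroup bounded by $Ce^{Ct}$, uniformly in $k$ and $\e\le1$.

For $\sigma>0$ and $g\in H_0^1$, solutions of \eqref{res} satisfy $\rho\in H^1$ and $\bw,\om\in H^2$. Indeed, once $\rho$ is eliminated, the coefficient $\e(1+b)+(\gamma D)^{-1}$ of $v''$ in the third equation has positive real part. So $v\in H^2$, and the rest follows from the other equations. This justifies the integrations by parts below.

\begin{proposition}\label{pro:res}
Let $M>1$. There exist $K,N,\e_0>0$ such that, for $\e\le\e_0$, $k\in\R$, $\sigma\ge K\e$ and $g\in H^1_0(\R_+)$, every solution of \eqref{res} satisfies $\|V\|\le\e^{-N}\|g\|_{H^1}$.
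\end{proposition}

The proof occupies Sections 2--5. The assumption $M>1$ is used only once, after \eqref{disp}.

\subsection{A Lagrangian identity}
Introduce the vertical displacement and the Lagrangian perturbations
\[
\xi=v/D,\qquad\tilde u=u+U'\xi,\qquad\tilde\theta=\theta+T'\xi,\qquad s=R\tilde\theta-(\gamma-1)p,\qquad\tilde V=(\tilde u,v,p,s).
\]
Let $\chi$ be either $1$, or a smooth nondecreasing function that vanishes near $0$ and equals $1$ for large $y$. Set
\begin{gather*}
J=\int(\chi^2)'p\bar\xi,\qquad\cD=\sigma\|\chi\tilde V\|^2+\e\|\chi G\|^2,\\
\mathcal R=\big\|(e^{-y}\chi+\chi')(\tilde V,\xi)\big\|+\sigma^{-1}\|g\|.
\end{gather*}

\begin{lemma}\label{lem:lag}
Let $\sigma\ge\e$. Suppose that $D_0=\la+ika$, with $a\in\R$, satisfies $|D_0|\ge\eta_0|k|$ and $|D-D_0|\le(1-\eta_0)|D_0|$ on $\supp\chi$, for some $\eta_0>0$. Then, with $\mathcal Q=|\na u|^2+|\na v|^2+b|d|^2+\f{\kappa R}{\gamma-1}|\na\theta|^2$,
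\begin{align}\label{lag}
\int\chi^2\Big(\f{D}{\bar D}R\big(|\tilde u|^2+|v|^2\big)+|p|^2+\f{|s|^2}{\gamma-1}+\f{\e}{\bar D}\mathcal Q\Big)
=J+O\Big(\f{\e\|\chi G\|\mathcal R+\|g\|\|\chi\tilde V\|}{|D_0|}\Big),
\end{align}
and
\begin{align}\label{action}
c_*\cD\le\Re(\bar D_0J)+C\e\mathcal R^2+C\sigma^{-1}\|g\|^2 .
\end{align}
The constants depend on $\eta_0$.
\end{lemma}

\begin{proof}
We have $RD\tilde u=RDu+Qv$ and $d=ik\tilde u+D\xi'$. By \eqref{ptheta},
\begin{align}\label{sxi}
Ds=\e h-RT'g,\qquad ik\tilde u/D+\xi'=s-p+RT'g/D .
\end{align}
Multiply the two momentum equations by the conjugates of $\chi^2\tilde u/D$ and $\chi^2\xi$, which vanish at the wall, and integrate. By \eqref{sxi}, up to terms containing $g$, the pressure contributes $\int\chi^2(|p|^2-p\bar s)-J$, and
\[
-(\gamma-1)p\bar s=|s|^2-R\tilde\theta\bar s=|s|^2-\e R\tilde\theta\,\bar h/\bar D .
\]
Now integrate by parts once in the viscous terms and in the term $\tilde\theta\Delta\bar\theta$. This produces $\e\chi^2\mathcal Q/\bar D$. The remaining terms come from the viscous heating, from derivatives of $\chi$, $R$, $1/D$, and from $\na(U'\xi)$, $\na(T'\xi)$. On $\supp\chi$ we have $|D|\approx|D_0|$ and
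\[
|D'/D|\lesssim e^{-y},\qquad|k\xi|+|\tilde\theta|\lesssim|\tilde V|,\qquad|\xi'|\lesssim|\tilde V|+\sigma^{-1}|g| .
\]
So these terms are $O(\e|D_0|^{-1}\|\chi G\|\mathcal R)$, which proves \eqref{lag}.

Since $D-D_0$ is purely imaginary,
\[
\Re\f{\bar D_0D}{\bar D}=\sigma\f{|D_0|^2-|D-D_0|^2}{|D|^2}\gtrsim\sigma,\qquad\Re\bar D_0=\sigma,\qquad\Re\f{\bar D_0}{\bar D}\gtrsim1 .
\]
Multiplying \eqref{lag} by $\bar D_0$, taking real parts and using Young's inequality gives \eqref{action}.
\end{proof}

\subsection{A contradicting sequence}
Suppose that Proposition \ref{pro:res} fails. Then there is a sequence of solutions with
\[
\e\to0,\qquad\sigma/\e\to\infty,\qquad\|V\|=1,\qquad\|g\|_{H^1}=O(\e^j)\quad\text{for every }j .
\]
By conjugation we may take $k\ge0$. We omit the index and pass to subsequences freely. Until the end of Section 5, constants are uniform along the sequence.

By \eqref{diss},
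\begin{align}\label{energy}
\sigma\|V\|^2+\e\|G\|^2\lesssim\|e^{-y}(v+g)\|\,\|V\| .
\end{align}
Thus $\sigma\lesssim\|e^{-y}v\|\le1$ and $\e k^2\|v\|\lesssim1$. It follows that $\sigma\e k^2\lesssim1$, and so $\e k\to0$.

Suppose that $|\la+ikM/2|\ge(1+\eta_1)kM/2$ for a fixed $\eta_1>0$. Then Lemma \ref{lem:lag} applies with $\chi=1$ and $a=M/2$. Here $J=0$, and Hardy's inequality gives $\|e^{-y}\xi\|\lesssim\|\xi'\|$. Hence $\mathcal R+\|V\|\lesssim\|\tilde V\|+\sigma^{-1}\|g\|$, and \eqref{action} gives $\|V\|\to0$, which is impossible.

Therefore $k>0$. Writing $\la=-ikc$, $c=c_r+ic_i$ and $\nu=\e/k$, we have
\begin{align}\label{regime}
c\to c_0,\quad|c_0-M/2|\le M/2,\quad\nu/c_i=\e/\sigma\to0,\quad\nu k^2\to0,\quad kc_i\lesssim1,\quad k\gtrsim\e .
\end{align}
In particular $\nu\to0$, and $c_0\in[0,M]$ if $c_0$ is real. Put
\[
A=U-c,\qquad n=RA^2,\qquad v=-ik\psi,\qquad P=p-\e(1+b)d,\qquad k_1=\max(1,k).
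\]
Then $\xi=-\psi/A$ and $\om=u'-k^2\psi$. We use the weights and the norm
\[
W=\begin{cases}e^{-y/2},&c_0\ne M,\\1,&c_0=M,\end{cases}\qquad\varpi=\min\Big(1,\f{e^{-y}}{|M-c|}\Big),\qquad\mathfrak N=\|W(u,v,p,\psi',\varpi\psi)\| .
\]
By \eqref{energy}, $\mathfrak N\gtrsim\e$. We rescale the solution so that $\mathfrak N=1$. Our aim is to prove that $\mathfrak N\to0$, using only $\mathfrak N\le1$.

After rescaling, $\|V\|\lesssim\e^{-1}$ and $g$ is still smaller than every power of $\e$. All parameters that we multiply or divide by are polynomially bounded in $\e^{-1}$. So the terms containing $g$ are negligible in every estimate, and {\it we no longer write them}. They do not enter traces at the wall, because $g(0)=0$.

With this convention, \eqref{res} and \eqref{ptheta} give
\begin{align}
P&=Q\psi-RAu-i\nu\om',\label{e1}\\
P'&=-k^2RA\psi-ik\e\om,\label{e2}\\
\psi'&=u+Ap+i\nu h.\label{e3}
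\end{align}
Since $d=ik(u-\psi')$, we also have
\begin{align}\label{basic}
\|W(p-P)\|\lesssim\e k,\qquad\|W\nu h\|\lesssim1,\qquad\|We^{-y}\psi\|\lesssim1 .
\end{align}

\section{Estimates of the sound waves}

In this section $c_0\ne M$. We call $\chi\not\equiv1$ an {\it outer cutoff} if it is as in Section 2.2 and $M-U<|M-c_0|$ on $\supp\chi$. For real $c_0$ this means $U>c_0$ there. On $\supp\chi$ we have $|A|\approx1$, and we define
\[
\eta=k\xi-\f{i\e\om}n+\f{i\e\kappa\theta'}A,\qquad Z=(P,\eta),\qquad E=n_r^2|\eta|^2+(n_r-1)|P|^2,
\]
where $n_r=R(U-c_r)^2$. Let $\beta$ be the square root of $1-(M-c)^2$ with $\Re\beta>0$.

\begin{lemma}\label{lem:outer}
For an outer cutoff $\chi$,
\begin{align}\label{flux}
c_*\cD\le k\Im\big((M-\bar c)J\big)+C\e .
\end{align}
If $c_0$ is real, then, with $\cD_1=\cD+\e k^2|J|+\e$,
\begin{align}\label{mor}
\int(\chi^2)'E+c_*\|\chi WZ\|^2\le C\cD_1 .
\end{align}
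If in addition $k$ is bounded, then
\begin{align}\label{incoming}
\int(\chi^2)'\big|\beta P+(M-c)^2\eta\big|^2\le Ck\|\chi WZ\|^2+o(\cD_1).
\end{align}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:lag} with $a=M$. Since $s=-i\nu h/A$ and $|\psi|\lesssim e^{y/2}$, we have $\mathcal R\lesssim1$. This gives \eqref{flux}.

The real part of \eqref{lag} gives
\[
\|\chi p\|^2\lesssim\|\chi(\tilde u,v)\|^2+\nu\|\chi G\|^2+|J|+\nu .
\]
Multiply this by $\e k^2$, and use $k|(\tilde u,v)|\lesssim G+e^{-y}|v|$, $|Z|\lesssim|p|+|v|+\e G$ and $\e k\to0$. We obtain $(\sigma+\e k^2)\|\chi Z\|^2\lesssim\cD_1$. Consequently,
\begin{align}\label{ferr}
\e k_1\int\chi^2G|Z|\lesssim\Big(\f{\e k_1^2}{\sigma+\e k^2}\Big)^{1/2}\cD_1 .
\end{align}
The right side is $O(\cD_1)$, and it is $o(\cD_1)$ if $k$ is bounded.

By \eqref{e1} and \eqref{e3}, $\xi'=(P+i\nu\om')/n-p-i\nu h/A$. The definition of $\eta$ removes the terms $\om'$ and $\theta''$ from this equation. With \eqref{e2} we get
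\begin{align}\label{ode}
P'=kn\eta+O(\e k_1G),\qquad\eta'=k(n^{-1}-1)P+O(\e k_1G).
\end{align}
Let $c_0$ be real. Then $n=n_r+O(c_i)$, $n_r\approx1$ and $n_r'\gtrsim e^{-y}$ on $\supp\chi$. Hence
\[
E'=n_r'\big(2n_r|\eta|^2+|P|^2\big)+O\big(\sigma|Z|^2+\e k_1G|Z|\big).
\]
Integrating against $\chi^2$ gives \eqref{mor}.

Finally, let $w=\beta P+(M-c)^2\eta$. Since $n=(M-c)^2+O(e^{-y})$, \eqref{ode} gives
\[
w'=k\beta w+O\big(ke^{-y}|Z|+\e k_1G\big).
\]
Multiply by $\chi^2\bar w$, integrate, and take the real part. As $\Re\beta>0$, \eqref{incoming} follows from \eqref{ferr}.
\end{proof}

\section{Estimates of the vorticity}

Differentiating \eqref{e1} and using \eqref{e2} and \eqref{e3}, we get the vorticity equation. The temperature equation comes from \eqref{ptheta}:
\begin{align}
RA\om+i\nu\Delta\om&=Q'\psi+A(Qp-R'u)+i\nu Qh,\label{vort}\\
RA\theta+i\nu h&=RT'\psi+(\gamma-1)Ap.\label{temp}
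\end{align}
Define
\[
\mu=(\nu e^{-2y})^{1/3},\qquad\m=|A|+\mu+\nu k^2,\qquad\m_0=\m(0),\qquad\ell=(\nu/\m_0)^{1/2}.
\]
By \eqref{regime}, $\m$ is bounded and $\nu/\m\to0$ uniformly. Also $\ell\le\nu^{1/3}$ and $k_1\ell\le1$. The vector $X=(\om,\theta)$ satisfies
\begin{align}\label{Xeq}
RAX+i\nu B\Delta X=\ba\psi+O\big(\m|(u,v,p)|+\nu|\om|\big),\qquad B=\begin{pmatrix}1&-\kappa Q\\0&\kappa\end{pmatrix},\quad\ba=\begin{pmatrix}Q'\\RT'\end{pmatrix}.
\end{align}

\subsection{A scalar estimate}

\begin{lemma}\label{lem:scalar}
Let $\kappa_0\in\{1,\kappa\}$, $L=RA+i\nu\kappa_0\Delta$ and $j\in\{0,-1\}$. If $f\in H^2(\R_+)$ and either $f(0)=0$ or $f'(0)=0$, then
\[
\big\|W\m^j\big(\m f,(\nu\m)^{1/2}f',\nu\Delta f\big)\big\|\lesssim\|W\m^jLf\| .
\]
\end{lemma}

\begin{proof}
Let $a(F,\phi)=\int RAF\bar\phi-i\nu\kappa_0\na F\cdot\overline{\na\phi}$. Put $A_r=U-c_r$ and $\vartheta=A_r/(|A_r|+\mu)$. Then $\vartheta A_r\ge|A_r|-\mu$ and $\nu|\vartheta'|^2\lesssim\mu+\nu$. For $F\in H^1$, the imaginary part of $a(F,F)$ and the real part of $a(F,\vartheta F)$ give
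\begin{gather*}
c_i\|F\|^2+\nu\|\na F\|^2\lesssim|a(F,F)|,\\
\int|A_r||F|^2\lesssim|a(F,\vartheta F)|+\int\mu|F|^2+\nu\|F\|_{H^1}^2 .
\end{gather*}
Fix a large $\Lambda$. Starting from $0$, lay consecutive intervals of length $\Lambda(\nu e^y)^{1/3}$, where $y$ is the left endpoint, as long as this length is at most $1$. On half of each interval $|A_r|\gtrsim\Lambda\mu$. Beyond the last interval $\mu\le\Lambda^2\nu$. Poincar\'e's inequality therefore gives
\[
\int\mu|F|^2\lesssim\Lambda^{-1}\int|A_r||F|^2+\Lambda^2\nu\|F\|_{H^1}^2 .
\]
Since $\nu\le c_i$, we conclude that
\begin{align}\label{form}
\int\m|F|^2+\nu|F'|^2\lesssim|a(F,F)|+|a(F,\vartheta F)| .
\end{align}

Now take $F=\tilde Wf$, with $\tilde W=W(\m+\Lambda_1\mu)^{j+1/2}$ and $\Lambda_1$ large. As $\nu e^{-2y}=\mu^3$,
\[
\nu|\tilde W'/\tilde W|^2\lesssim\Lambda_1^{-2}\mu+\nu\le(\Lambda_1^{-2}+o(1))\m .
\]
So, for $\phi=F$ and $\phi=\vartheta F$, the difference $a(F,\phi)-a(f,\tilde W\phi)$ is absorbed by the left side of \eqref{form}. Under either boundary condition, $a(f,\tilde W\phi)=\int\tilde W\bar\phi\,Lf$. This bounds $f$ and $f'$. The equation then bounds $\nu\Delta f$.
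\end{proof}

\subsection{The wall layer}
Let $A_0(z)=\int_{e^{i\pi/6}z}^\infty\mathrm{Ai}(t)\,dt$. We use the following result from \cite[Section 8]{CLWZ}, which goes back to Romanov \cite{Rom}: for $\Im z\le0$, $A_0(z)\neq0$ and
\begin{align}\label{airy}
\Big|\f{A_0'(z)}{A_0(z)}\Big|\le C(1+|z|^{1/2}),\qquad\Re\f{A_0'(z)}{A_0(z)}\le-c_*(1+|z|^{1/2}).
\end{align}

\begin{lemma}\label{lem:wall}
The equation
\begin{align}\label{walleq}
R(0)\big(U'(0)y-c\big)\om_b+i\nu\Delta\om_b=0
\end{align}
has a solution, analytic in $c$ for $c_i>0$, such that $\Omega_b(y)=\int_y^\infty\om_b$ satisfies
\[
\Omega_b(0)=1,\qquad|\Omega_b|\le e^{-c_*y/\ell},\qquad|\om_b|+\ell|\om_b'|\lesssim\ell^{-1}e^{-c_*y/\ell}.
\]
Moreover, $\Gamma=-\ell^2\om_b'(0)$ lies in a fixed compact subset of $\mathbb C\setminus(-\infty,0]$.
\end{lemma}

\begin{proof}
Let $\delta_0=(\nu/Q(0))^{1/3}$ and $z_0=-(R(0)c+i\nu k^2)/(Q(0)\delta_0)$. Then $\Im z_0\le0$ and $(1+|z_0|^{1/2})/\delta_0\approx1/\ell$. Take $\Omega_b=A_0(z_0+y/\delta_0)/A_0(z_0)$ and $\om_b=-\Omega_b'$. This solves \eqref{walleq}. The bounds on $\Omega_b$ and $\om_b$ follow from \eqref{airy}, because $\int_0^Y|z_0+t|^{1/2}dt\gtrsim Y|z_0|^{1/2}$. The bound on $\om_b'$ follows by integrating \eqref{walleq} from infinity.

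By \eqref{airy}, $\ell\om_b(0)$ is bounded and has real part at least $c_*$. Since $|\om_b(0)|^2\le2\|\om_b\|\|\om_b'\|$, we get $\|\om_b'\|^2\gtrsim\ell^{-3}$. Testing \eqref{walleq} with $\om_b$ gives
\[
-\Re\big(\om_b'(0)\overline{\om_b(0)}\big)=\|\om_b'\|^2+\big(k^2+R(0)c_i/\nu\big)\|\om_b\|^2\gtrsim\ell^{-3}.
\]
So $-\ell\om_b'(0)/\om_b(0)$ is also bounded and has real part at least $c_*$. The product of these two numbers is $\Gamma$.
\end{proof}

\subsection{The critical layer}
If $0<c_r<M$, define $y_c$ by $U(y_c)=c_r$, and put
\[
z=y-y_c,\qquad\delta=e^{y_c}\m(y_c),\qquad r=\min(y_c,1/k_1).
\]
On $R,U',Q,B,\ba,\psi$, a subscript $c$ denotes the value at $y_c$. We say that there is a {\it critical layer} if $0<c_r<M$ and $\delta<r$, and we then set $I=(y_c-r,y_c+r)$. Otherwise we set $I=\emptyset$. In both cases,
\begin{align}\label{offI}
e^{-y}/\m\lesssim\varpi\,(k_1+1/y)\qquad\text{for }y\notin I .
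\end{align}
Indeed, $|A|\gtrsim|M-c|$ where $e^{-y}\le c_*|M-c|$. Elsewhere $\varpi\approx1$, and we use $\m\gtrsim e^{-y}\min(1,|z|+\delta)$ if $0<c_r<M$, and $\m\gtrsim e^{-y}\min(1,y)$ if not.

If there is no critical layer, we set $X_c=0$. Suppose that there is one. Then $|M-c|\approx e^{-y_c}$, so $y_c$ is bounded unless $c_0=M$. On $I$ we have $W\approx\varpi\approx1$ and $\m\approx e^{-y_c}(|z|+\delta)$. By Hardy's inequality $\|(\psi',\psi/r)\|_{L^2(I)}\lesssim1$, and so
\begin{align}\label{psic}
\sup_I|\psi|\lesssim r^{1/2}.
\end{align}
Define the matrix function
\[
\Psi(z)=i\int_0^\infty e^{-i\tau z}\mathcal A(\tau)\,d\tau,\qquad\mathcal A(\tau)=\exp\Big(-\f{c_i\tau}{U'_c}-\f\nu{Q_c}\Big(\f{\tau^3}3+k^2\tau\Big)B_c\Big).
\]
An integration by parts in $\tau$ shows that
\begin{align}\label{Psieq}
(Q_cz-iR_cc_i)\Psi+i\nu B_c\Delta\Psi=Q_c\,\mathrm{Id}.
\end{align}
The matrix $B_c$ is bounded and has eigenvalues $1$ and $\kappa$. By the definition of $\delta$, the functions $\mathcal A(\cdot/\delta)$ are therefore bounded in the Schwartz class of $[0,\infty)$. Since $\mathcal A(0)=\mathrm{Id}$, comparison with $e^{-\delta\tau}$ gives
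\begin{align}\label{Psi}
|\pa_z^j\Psi|\lesssim(|z|+\delta)^{-1-j},\qquad\Psi=\f{\mathrm{Id}}{z-i\delta}+\Psi_1,\quad|\Psi_1|\lesssim\f\delta{(|z|+\delta)^2},\quad\int_\R\Psi_1=0 .
\end{align}
Fix an even $\chi_0\in C_c^\infty(-1,1)$ equal to $1$ on $[-\f12,\f12]$, and set
\[
X_c=(\om_c,\theta_c)=\chi_0(z/r)\,\Psi(z)\,Q_c^{-1}\ba_c\psi_c .
\]
The real part of $(z-i\delta)^{-1}$ is odd, so \eqref{psic} and \eqref{Psi} imply
\begin{align}\label{prim}
|\om_c|\lesssim\f{r^{1/2}}{|z|+\delta},\qquad\Big|\int_0^y\om_c\Big|\lesssim r^{1/2}\Big(1+\log_+\f r{|z|}\Big).
\end{align}

\subsection{Decomposition of the vorticity}

\begin{proposition}\label{pro:vort}
We have $\om=\al\om_b+\om_c+\om_r$, where $\al\in\mathbb C$ and
\begin{gather}
P(0)=i\m_0\Gamma\al,\qquad|\al|\lesssim\Big|\int\om e^{-k_1y}\Big|+k_1^{-1/2}\lesssim k_1^{1/2},\label{alpha}\\
\|W\om_r\|+\|W(\nu/\m)^{1/2}\om_r'\|\lesssim1.\label{rem}
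\end{gather}
Moreover,
\begin{gather}
\nu\|WG\|^2\lesssim1,\qquad\nu\|W\om'\|\to0,\label{visc}\\
\|W\nu h\|+\|W(\psi'-u)\|\lesssim\|We^{-y}\psi\|+\|WAp\|+o(1).\label{div}
\end{gather}
\end{proposition}

\begin{proof}
Let $\al=\om'(0)/\om_b'(0)$. Then \eqref{e1} at $y=0$ gives the formula for $P(0)$. The remainder
\[
X_r=(\om_r,\theta_r)=X-X_c-\al(\om_b,0)
\]
satisfies $\om_r'(0)=\theta_r(0)=0$. We claim that $F=RAX_r+i\nu B\Delta X_r$ obeys
\begin{align}\label{Fest}
\|WF/\m\|\lesssim1+|\al|\ell^{1/2}+o(1)\|W\om_r\| .
\end{align}

\underline{The source $\ba\psi$.} Outside $I$, we have $\|W\ba\psi/\m\|\lesssim1$ by \eqref{offI} and Hardy's inequality. On $I$,
\[
\m^{-1}\big|\ba\psi-\chi_0(z/r)\ba_c\psi_c\big|\lesssim\f{|\psi-\psi_c|}{|z|}+\f{|\psi_c|}r .
\]
This is bounded in $L^2(I)$ by Hardy's inequality and \eqref{psic}.

\underline{The critical layer.} By the definition of $\delta$, we have $c_i+\nu k^2\le e^{-y_c}\delta$ and $\nu\le e^{-y_c}\delta^3$. On $I$,
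\[
|RA-(Q_cz-iR_cc_i)|\lesssim e^{-y_c}|z|(|z|+\delta),\qquad|B-B_c|\lesssim|z| .
\]
Hence \eqref{Psieq} and \eqref{Psi} give
\[
\big|RAX_c+i\nu B\Delta X_c-\chi_0(z/r)\ba_c\psi_c\big|+\nu|\om_c|\lesssim\m|\psi_c|/r .
\]
After division by $\m$, this is again bounded in $L^2(I)$.

\underline{The wall layer.} By \eqref{walleq}, its contribution to $F$, including its share of the term $\nu|\om|$ in \eqref{Xeq}, is $O\big((y^2+|c|y+\nu)|\al\om_b|\big)$. For $y\le1$ we have $y+\m_0\lesssim\m(1+y/\ell)$, and $\nu=\ell^2\m_0$. So this contribution divided by $\m$ is $O(|\al|e^{-c_*y/\ell})$. For $y\ge1$ the same bound follows from $\m\ge\nu$ and $\ell\le\nu^{1/3}$. This proves \eqref{Fest}.\smallskip

Since $B$ is triangular, we can apply Lemma \ref{lem:scalar} with $j=-1$, first to $\theta_r$ and then to $\om_r$. We obtain
\begin{align}\label{Xr}
\|WX_r\|+\|W(\nu/\m)^{1/2}X_r'\|\lesssim1+|\al|\ell^{1/2}.
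\end{align}
To bound $\al$, note that
\[
\Big|\int\om_be^{-k_1y}\Big|=\Big|1-k_1\int\Omega_be^{-k_1y}\Big|\ge\f{c_*}{c_*+k_1\ell}\gtrsim1 .
\]
By \eqref{prim} and \eqref{Xr}, $|\int(\om_c+\om_r)e^{-k_1y}|\lesssim k_1^{-1/2}(1+|\al|\ell^{1/2})$. Also
\[
\int\om e^{-k_1y}=\int(k_1u-k^2\psi)e^{-k_1y}=O(k_1^{1/2}).
\]
As $\ell\to0$, this proves \eqref{alpha}. Then $|\al|\ell^{1/2}\lesssim1$, and \eqref{rem} follows.

For \eqref{visc}, we use $G\lesssim|\om|+|\na\theta|+k|(u,v,\psi')|$ and $\nu k^2\to0$. The part $X_r$ is controlled by \eqref{Xr}. The other two parts satisfy
\begin{gather*}
\nu\|(X_c,\na X_c)\|^2\lesssim\nu\delta^{-3}\lesssim1,\\
\nu\|\al\om_b\|^2+\nu^2\|\al\om_b'\|^2\lesssim\nu k_1/\ell=(\nu k_1^2\m_0)^{1/2}\to0 .
\end{gather*}
Finally, \eqref{div} follows from Lemma \ref{lem:scalar} with $j=0$ applied to \eqref{temp}, together with \eqref{visc} and \eqref{e3}.
\end{proof}

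\section{Proof of the resolvent estimate}

We show that $\mathfrak N\to0$ in every regime. Note that \eqref{visc} gives $\e\|WG\|\lesssim k\nu^{1/2}\to0$.

\subsection{Short waves: $k\to\infty$}
Here $c_i\lesssim1/k$, so $c_0\in[0,M]$. Also $\|W\psi\|\le1/k$.\smallskip

\underline{Estimate of the pressure.} If $c_0=M$, let $\chi_1=1$. If $c_0<M$, then \eqref{H2} gives $(U-c_0)^2<T$ on a neighborhood of $\{U\le c_0\}$. In this case choose $\chi_1$ compactly supported in that neighborhood, and an outer cutoff $\chi$ such that $\chi_1=1$ wherever $\chi\neq1$. In both cases $\Re(T-A^2)\ge c_*$ on $\supp\chi_1$.

By \eqref{e1}, \eqref{e2} and \eqref{visc}, we have $TP=-Au+o(1)$ and $TP'/k=-kA\psi+o(1)$ in $L^2(\supp\chi_1)$. Integrating by parts and using \eqref{e3}, we find
\begin{align*}
\int\chi_1^2T\big(|P|^2+k^{-2}|P'|^2\big)&=\int\chi_1^2A(\psi'-u)\bar P+o(1)\\
&=\int\chi_1^2A^2|P|^2+i\nu\int\chi_1^2Ah\bar P+o(1).
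\end{align*}
In the last integral $h=\kappa\theta''+O(kG)$, and we integrate $\theta''$ by parts. The interior terms are $O(\nu k\|WG\|)=o(1)$. Since $\nu\|W\theta''\|\lesssim1$ by \eqref{basic}, the trace inequality gives $|\nu\theta'(0)|^2\lesssim\nu^{1/2}$. It also gives $|P(0)|^2\lesssim k$. So the boundary term is $o(1)$ as well, and
\[
\|\chi_1(P,P'/k)\|\to0 .
\]
If $c_0<M$, \eqref{e2} now shows that $Z\to0$ in $L^2(\supp\chi')$ and that $kJ\to0$. By \eqref{flux} and \eqref{mor}, $\|\chi WZ\|\to0$. Thus $\|Wp\|\to0$ in both cases.\smallskip

\underline{Estimate of the velocity.} By \eqref{div}, $\|W(\psi'-u)\|\to0$. Hence
\[
\int\om e^{-ky}=k\int(u-\psi')e^{-ky}=o(k^{1/2}),
\]
and \eqref{alpha} gives $|\al|\ell^{1/2}\to0$. From $\om=u'-k^2\psi$ we get
\[
\|W(u,v)\|^2=-\int\om W^2\bar\psi+o(1).
\]
The part $\al\om_b$ contributes $O(|\al|\ell^{1/2})$ to the integral, because $\psi(0)=0$. The part $\om_r$ contributes $O(1/k)$. The part $\om_c$ contributes $O(r)$, by an integration by parts on $I$ with \eqref{psic} and \eqref{prim}. Therefore $\mathfrak N\to0$.

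\subsection{Bounded wave numbers: the inviscid limit}\label{sec:limit}
From now on $k\to k_0\in[0,\infty)$, and we may assume that $\al\to\al_0$. The functions $\psi$ and $P$ are bounded in $H^1_{loc}([0,\infty))$, so they converge locally uniformly. By Proposition \ref{pro:vort} and \eqref{prim}, $u=\int_0^y(\om+k^2\psi)$ converges strongly in $L^2_{loc}([0,\infty))$. By \eqref{visc}, $\nu h\to0$ in distributions.

We mark limits with the subscript $\infty$. They satisfy $\psi_\infty(0)=0$ and
\begin{align}\label{inv}
P_\infty=Q\psi_\infty-RA_\infty u_\infty,\qquad P_\infty'=-k_0^2RA_\infty\psi_\infty,\qquad\psi_\infty'=u_\infty+A_\infty P_\infty .
\end{align}
Where $A_\infty=U-c_0\ne0$, this is equivalent to
\begin{align}\label{inv2}
P_\infty'=k_0^2n_\infty\xi_\infty,\qquad\xi_\infty'=(n_\infty^{-1}-1)P_\infty .
\end{align}
If $c_0$ is real, then on the same set
\begin{align}\label{mono}
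(P_\infty\bar\xi_\infty)'=k_0^2n_\infty|\xi_\infty|^2+(n_\infty^{-1}-1)|P_\infty|^2 .
\end{align}
In particular, the flux $\mathcal J=\Im(P_\infty\bar\xi_\infty)=R\Im(u_\infty\bar\psi_\infty)$ is then locally constant.

\begin{lemma}\label{lem:zero}
If $c_0\ne M$ and $\psi_\infty=P_\infty=0$, then $\mathfrak N\to0$.
\end{lemma}

\begin{proof}
By \eqref{inv}, $(u,v,p,\psi)\to0$ in $L^2_{loc}$. For an outer cutoff we have $J\to0$. If $\Im c_0>0$, then \eqref{flux} divided by $k$ gives $\|\chi(p,v)\|\to0$. If $c_0$ is real, then \eqref{flux} and \eqref{mor} give $\|\chi W(p,v)\|\to0$. Since $|\psi|\lesssim e^{y/2}$ and $\varpi\approx e^{-y}$, dominated convergence gives $\|W\varpi\psi\|\to0$. Now \eqref{e1} gives $\|\chi Wu\|\to0$, and \eqref{div} gives $\|W\psi'\|\to0$.
\end{proof}

We next show that the limit vanishes when $c_0\ne M$.\smallskip

\underline{Case 1: $\Im c_0>0$.} By \eqref{flux}, $\|\chi\tilde V\|\lesssim1$. If $k_0=0$, then $P_\infty$ is constant and square integrable. So $P_\infty=0$, and $\xi_\infty=0$ by \eqref{inv2}.

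If $k_0>0$, then $P_\infty,u_\infty,\psi_\infty\in L^2$. We use an identity of the type used by Ripa \cite{Ripa} for shallow water, and drop the subscript $\infty$ in this paragraph. By \eqref{inv}, $(Ru)'-k_0^2R\psi-QP=Q'\psi/A$. A direct computation then gives
\begin{align*}
\big(\Im(P\bar\psi)\big)'&=(\Im c_0)\big(R|u|^2+k_0^2R|\psi|^2+|P|^2\big)-Q\Im(u\bar\psi),\\
\big(R\Im(u\bar\psi)\big)'&=(\Im c_0)\big(2R\Re(u\bar P)+Q'|\xi|^2\big).
\end{align*}
So the derivative of $\Im\big((P+(U-M)Ru)\bar\psi\big)$ is $\Im c_0$ times
\[
R|u|^2+|P|^2+2(U-M)R\Re(u\bar P)+k_0^2R|\psi|^2+(U-M)Q'|\xi|^2 .
\]
This form is positive definite by \eqref{H2}. An integrable nondecreasing function that vanishes at $0$ is zero. Hence the limit vanishes.\smallskip

\underline{Case 2: $0<c_0<M$.} There is a critical layer, with $\delta\to0$, $r\gtrsim1$ and $y_c\to y_0>0$. By \eqref{Psi} and \eqref{rem}, near $y_0$ we have
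\begin{align}\label{plemelj}
u_\infty'-\f{Q'(y_0)}{Q(y_0)}\,\f{\psi_\infty(y_0)}{y-y_0-i0}\in L^2 .
\end{align}
Since $\psi_\infty\in C^{1/2}$, it follows that
\[
\mathcal J(y_0+)-\mathcal J(y_0-)=\pi\f{Q'(y_0)}{U'(y_0)}|\psi_\infty(y_0)|^2 .
\]
The wall condition gives $\mathcal J(y_0-)=0$, and \eqref{flux} divided by $k$ gives $\mathcal J(y_0+)\ge0$. As $Q'<0$, we get $\psi_\infty(y_0)=0$.

Now $u_\infty$ is $H^1$ near $y_0$. By \eqref{inv}, $P_\infty(y_0)=0$ and $\xi_\infty$ is continuous at $y_0$. On $(0,y_0)$ we have $n_\infty<1$. Integrating \eqref{mono} over this interval gives $P_\infty=0$ there, and then $\xi_\infty=0$ on $[0,y_0]$. For $y>y_0$, \eqref{inv2} gives $|\xi_\infty(y)|\lesssim(y-y_0)^2\sup_{[y_0,y]}|\xi_\infty|$. So the limit vanishes near $y_0$, and hence everywhere.\smallskip

\underline{Case 3: $c_0=0$.} If there is a critical layer, then $r\to0$. By \eqref{prim} and \eqref{rem}, $u_\infty\in H^1_{loc}([0,\infty))$ and $u_\infty(0)=\al_0$. Since $\m_0\to0$, \eqref{alpha} gives $P_\infty(0)=0$. Thus
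\[
\xi_\infty(0+)=-\al_0/U'(0),\qquad\mathcal J\equiv0 .
\]
Let $\beta\to\beta_0$. Since $\Re\beta>0$ and $\Im\beta^2>0$, we have
\[
\beta_0=i\sqrt{M^2-1}\quad\text{if }M>1,\qquad\beta_0=\sqrt{1-M^2}\quad\text{if }M<1 .
\]

Consider first $k_0=0$. By \eqref{inv2}, $P_\infty=0$ and $\xi_\infty\equiv-\al_0/U'(0)$. We determine $\al_0$ by looking at the pressure on the smaller scale $\mathfrak p=\m_0+k$. By \eqref{e2} and \eqref{visc}, $P'=o(k)$ in $L^2_{loc}([0,\infty))$. For an outer cutoff $\chi$ we therefore have, in $L^2(\supp\chi')$,
\begin{align}\label{match}
P=i\m_0\Gamma\al+o(\mathfrak p),\qquad\eta=-k\al/U'(0)+o(\mathfrak p).
\end{align}
By \eqref{basic}, $|J|\lesssim\mathfrak p$. Also $\e=k\nu\le k\m_0^3$. So \eqref{flux} gives $\cD_1\lesssim\mathfrak p^2$, and \eqref{mor} gives $\|\chi WZ\|\lesssim\mathfrak p$. The right side of \eqref{incoming} is thus $o(\mathfrak p^2)$. Inserting \eqref{match}, we arrive at
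\begin{align}\label{disp}
\al\Big(i\m_0\Gamma-\f{kM^2}{\beta_0U'(0)}\Big)=o(\m_0+k).
\end{align}

We now use $M>1$ to finish Case 3. The bracket in \eqref{disp} equals
\[
i\Big(\m_0\Gamma+\f{kM^2}{U'(0)\sqrt{M^2-1}}\Big).
\]
By Lemma \ref{lem:wall}, its modulus is at least $c_*(\m_0+k)$. Hence $\al_0=0$, and the limit vanishes when $k_0=0$.

If $k_0>0$, choose $\chi$ with $RU^2>1$ on $\supp\chi'$, which is possible because $M>1$. Since $\mathcal J\equiv0$, \eqref{flux} gives $\cD_1\to0$. The form $E$ is positive definite on $\supp\chi'$, so \eqref{mor} shows that the limit vanishes on an interval. By \eqref{inv2} it vanishes everywhere.

\subsection{Bounded wave numbers: the case $c_0=M$}
Now $W=1$, and a critical layer may escape to infinity. Put $y_*=-\log|M-c|\to\infty$, and assume that $(M-c)/|M-c|\to\zeta$.\smallskip

\underline{Near the wall.} Since $\varpi\to1$, the limits $P_\infty,u_\infty,\psi_\infty$ lie in $L^2$. By \eqref{inv} and $U'\approx M-U$, the function $P_\infty\bar\xi_\infty$ is integrable. It vanishes at $0$, and it is nondecreasing by \eqref{mono}, because $n_\infty<1$. So the limit vanishes. As $A$ is small for large $y$ and $|\psi|\le y^{1/2}$, we get $\|A(u,p)\|+\|e^{-y}\psi\|\to0$. By \eqref{div} and \eqref{e1},
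\begin{align}\label{tail}
\|\nu h\|+\|\psi'-u\|+\|p\|\to0 .
\end{align}

\underline{Near $y_*$.} As in Section \ref{sec:limit}, $\psi(y_*+\cdot)\to\phi$ locally uniformly and $u(y_*+\cdot)\to\phi'$ in $L^2_{loc}(\R)$. The limit satisfies $\phi',\,k_0\phi,\,\min(1,e^{-y})\phi\in L^2(\R)$. Divide \eqref{vort} by $|M-c|$. Using \eqref{H1}, \eqref{tail} and $\nu/|M-c|\to0$, we find
\[
\phi''-k_0^2\phi=\mathcal V\phi,\qquad\mathcal V=\f{u_*e^{-y}}{u_*e^{-y}-\zeta},
\]
away from the pole of $\mathcal V$. By the bounds on $\phi$ and Hardy's inequality, $\phi'\bar\phi\to0$ along sequences tending to $\pm\infty$.

If $\zeta\neq1$, then $\int|\phi'|^2+(k_0^2+\mathcal V)|\phi|^2=0$. Either $\Im\mathcal V$ has a strict sign, or $\zeta=-1$ and $\mathcal V>0$. So $\phi=0$.

If $\zeta=1$, there is a critical layer with $\delta\to0$ and $y_c-y_*\to y_0=\log u_*$. As in \eqref{plemelj}, $\phi''+\phi(y_0)(y-y_0-i0)^{-1}\in L^2_{loc}$. The function $\Im(\phi'\bar\phi)$ vanishes on both sides of $y_0$, and its jump is $-\pi|\phi(y_0)|^2$. Hence $\phi(y_0)=0$ and $\phi\in H^2_{loc}$. On $(-\infty,y_0)$ we have $\mathcal V>0$, so $\phi=0$ there. For $y>y_0$ we then have $|\phi'(y)|\lesssim(y-y_0)\sup_{[y_0,y]}|\phi'|$. So again $\phi=0$.\smallskip

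\underline{The remaining region.} Fix a large $L_0$. Let $0\le\chi_2\le1$ vanish on $[0,1]\cup[y_*-L_0,y_*+L_0]$, equal $1$ at distance at least $1$ from this set, and have bounded derivative. On $\supp\chi_2$ we have $\om_c=0$ and $\m\approx|A|\approx e^{-y}+|M-c|$. There $|Q'/A|+|Q/A|\lesssim\varpi$, and $\Re(Q'/(RA))\ge c_*$ for $y<y_*$.

Multiply \eqref{vort} by $\chi_2\bar\psi/(RA)$ and integrate. After one integration by parts, the term $\nu\Delta\om$ is bounded by
\[
C\big\|(\nu/\m)(\om,\om')\big\|_{L^2(\supp\chi_2)}\,\|(\psi',k\psi,\varpi\psi)\| .
\]
This tends to zero by \eqref{rem} and Lemma \ref{lem:wall}. The last two terms of \eqref{vort} contribute $O(\|e^{-y}\psi\|+\|\nu h\|)=o(1)$. With $\om=u'-k^2\psi$, \eqref{tail} and the local convergence just proved, we obtain
\[
\int\chi_2\Big(|u|^2+|v|^2+\Re\f{Q'}{RA}|\psi|^2\Big)\to0 .
\]
Finally, $\int_{y>y_*}\varpi|\psi|^2\to0$ by dominated convergence. Hence $\|(u,v,\varpi\psi)\|\to0$, and \eqref{tail} gives $\mathfrak N\to0$.\smallskip

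Every regime contradicts $\mathfrak N=1$. This proves Proposition \ref{pro:res}.\qed

\section{Proof of Theorems \ref{thm:main} and \ref{thm:sub}}

We write $X\preceq Y$ if $X\le\e^{-C}Y$ for a fixed $C$ and all small $\e$. Returning to the original variables changes Sobolev norms by powers of $\e$, and turns $e^{K\e t}$ into $e^{Kt}$.

\subsection{Linear stability}
Let $\sigma\ge K\e$ with $K$ large, and let $(\la-\cL_k)V=F$. By \eqref{diss}, $V_1=(\la-\cL_k^0)^{-1}F$ satisfies $\|V_1\|+\|v_1\|_{H^1}\lesssim\e^{-1}\|F\|$. The difference $V-V_1$ solves \eqref{res} with $g=v_1$. So Proposition \ref{pro:res} gives $\|V\|\preceq\|F\|$. Large $\la$ belong to the resolvent set. By continuation, so does the whole half-plane $\Re\la\ge K\e$, and there $\|(\la-\cL_k)^{-1}\|\preceq1$ uniformly in $k$.

Let $V(t)=e^{t\cL_k}V_0$. Take a smooth $\varphi(t)$ with $\varphi(0)=0$ and $\varphi=1$ for $t\ge1$. Then $(\pa_t-\cL_k)(\varphi V)=\varphi'V$, and the Paley-Wiener theorem gives $\int_0^\infty e^{-2K\e t}\|V\|^2dt\preceq\|V_0\|^2$. Since $\|V(t)\|\le C\|V(t')\|$ for $0\le t-t'\le1$, we conclude that
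\begin{align}\label{semi}
\|e^{t\cL_k}\|\preceq e^{K\e t}.
\end{align}
Plancherel's theorem in $x$ proves part (1) of Theorem \ref{thm:main}.

\subsection{Nonlinear stability}
In this subsection norms are taken on $\R^2_+$. The perturbation $V=(\rho,\bw)$, with $\bw=(\bu,\theta)$, solves $\pa_tV=\cL V+\cN$. Here $\cN_\rho=-\bu\cdot\na\rho-\rho\dv\bu$. The component $\cN_\bw$ is a sum of terms of the types
\[
V\,V,\qquad V\,\na V,\qquad\na\bu\,\na\bu,\qquad\rho\,\na^2\bw,
\]
with smooth bounded coefficients depending on $(y,V)$.

For fixed $\e$ and small $H^2$ data with $\bw\in H^1_0$, the standard iteration (see \cite{MN,VZ}) gives a unique local solution with $V\in C_tH^2$, $\bw\in L^2_tH^3$ and $\pa_t\bw\in L^2_tH_0^1$. It continues as long as $\|V\|_{H^2}$ stays small. So it suffices to prove an a priori estimate. We follow the scheme of \cite{MN}; the top-order computations are justified by the usual regularization.

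Fix $\sigma=2K\e$ and a time $t$, and define
\begin{gather*}
\mathcal E=\|V\|_{H^2}^2+\|\pa_tV\|^2,\qquad\mathcal G=\mathcal E+\|\bw\|_{H^3}^2+\|\pa_t\bw\|_{H^1}^2,\qquad\mathfrak e=\sup_{[0,t]}\mathcal E^{1/2},\\
[f]^2=\int_0^te^{-2\sigma t'}\|f\|^2dt',\qquad\Xi=\mathcal E(0)+\mathfrak e\int_0^te^{-2\sigma t'}\mathcal G\,dt' .
\end{gather*}
Assume that $\mathfrak e\le\e^{N_1}$, with $N_1$ large. We use the embeddings $H^2\subset L^\infty$, $H^1\subset L^4\cap L^8$ and $L^{4/3}\subset H^{-1}$. Writing $V\na\pa_tV$ and $\rho\na^2\pa_t\bw$ as a derivative plus a remainder, we get
\begin{align}\label{nl}
\|\cN\|\lesssim\mathfrak e\|V\|_{H^2},\qquad\|\cN_\bw\|_{H^1}+\|\pa_t\cN_\bw\|_{H^{-1}}\lesssim\mathfrak e\,\mathcal G^{1/2}.
\end{align}
By \eqref{semi} and Duhamel's formula, $[V]^2\preceq\|V(0)\|^2+[\cN]^2\preceq\Xi$.\smallskip

\underline{Tangential derivatives.} The operators $\pa_\tau\in\{1,\pa_x,\pa_x^2,\pa_t\}$ commute with $\cL$ and preserve the boundary conditions. We have $|\langle\pa_\tau\cN,\pa_\tau V\rangle|\lesssim\mathfrak e\mathcal G$, by \eqref{nl} and an integration by parts in the term $\bu\cdot\na\pa_\tau\rho$. So \eqref{diss} gives
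\[
e^{-2\sigma t}\|\pa_\tau V(t)\|^2+[\pa_\tau V]^2+[\na\pa_\tau\bw]^2\preceq\Xi+[\pa_\tau v]^2 .
\]
Take $\pa_\tau=1,\pa_x,\pa_x^2$ in this order. Each time, the last term has already been bounded. For $\pa_\tau=\pa_t$, use
\[
\|\pa_tv\|^2\le\|\pa_tv\|_{H^1}\|\pa_tv\|_{H^{-1}},\qquad\|\pa_tv\|_{H^{-1}}\lesssim\|(V,\na\bw,\cN)\|,
\]
and Young's inequality. Thus the left side is $\preceq\Xi$ in all four cases.\smallskip

\underline{Normal derivatives.} Differentiate the continuity equation in $y$, and eliminate $\pa_y^2v$ with the vertical momentum equation. This gives
\begin{align}\label{rhoy}
(\pa_t+U\pa_x+\bu\cdot\na)\pa_y\rho+\f{\pa_y\rho}{\e\gamma(1+b)}=S_1+S_2 .
\end{align}
Here $\|S_2\|_{H^1}\preceq\mathfrak e\,\mathcal G^{1/2}$. The term $S_1$ is a linear combination of $V$, $\pa_x\rho$, $\na\bw$, $\na\pa_x\bw$ and $\pa_tv$, with smooth coefficients of size $O(\e^{-1})$.

The tangential estimates control $S_1$ and $\pa_xS_1$. Energy estimates for \eqref{rhoy} and its $x$-derivative give
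\[
e^{-2\sigma t}\|f(t)\|^2+[f]^2\preceq\Xi\qquad\text{for }f=\pa_y\rho,\ \pa_x\pa_y\rho .
\]
The equations for $\bw$ then give $[\pa_y^2\bw]^2+[\pa_x\pa_y^2\bw]^2\preceq\Xi$. This controls $\pa_yS_1$, so the $y$-derivative of \eqref{rhoy} gives the same bound for $f=\pa_y^2\rho$. The equations for $\bw$ now give $[\pa_y^3\bw]^2\preceq\Xi$. Finally, elliptic regularity gives $\|\bw\|_{H^2}\preceq\|(\pa_t\bw,V,\na\rho,\cN)\|$, and the term $\cN$ is absorbed by \eqref{nl}.\smallskip

Altogether,
\[
e^{-2\sigma t}\mathcal E(t)+\int_0^te^{-2\sigma t'}\mathcal G\,dt'\preceq\Xi,
\]
with an exponent that does not depend on $N_1$. For large $N_1$ the integral in $\Xi$ is absorbed. The equations give $\mathcal E\lesssim\|V\|_{H^2}^2$. Hence
\[
\mathcal E(t)^{1/2}\preceq e^{2K\e t}\|V(0)\|_{H^2}\qquad\text{as long as }\mathfrak e\le\e^{N_1}.
\]
We return to the original variables, rename $2K$ as $K$, and take $N$ large. A continuity argument proves part (2) of Theorem \ref{thm:main}.\qed

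\subsection{Proof of Theorem \ref{thm:sub}}
Let $M<1$ and $\beta_0=\sqrt{1-M^2}$. Take $k=\hat k\e^{1/4}\le1$ with $\hat k\in[k_*,2k_*]$, where $k_*$ is a large constant. The bracket in \eqref{disp} is the analytic function
\[
\mathcal F(c)=-i\nu\om_b'(0)-R(0)c_1,\qquad c_1=\f{kM^2}{\beta_0Q(0)} .
\]

\underline{A zero of $\mathcal F$.} Integrating \eqref{walleq} over $\R_+$ gives
\[
\mathcal F(c)=R(0)(c-c_1)-Q(0)\int y\om_b+i\nu k^2 .
\]
Let $\ell_1=(\nu/(R(0)c_1))^{1/2}\approx k\hat k^{-2}$. Let $\mathbb D$ be the closed disc with center $c_2=c_1+U'(0)e^{i\pi/4}\ell_1$ and radius $U'(0)\ell_1/2$. On $\mathbb D$ we have $\ell\approx\ell_1$ and
\[
\Re\la=kc_i\approx k\ell_1\approx\e^{1/2}.
\]
As $k_*\to\infty$, the function $f(Y)=\ell_1\om_b(\ell_1Y)$ solves $f''=(-i+o(1))f$ locally uniformly. By Lemma \ref{lem:wall}, it decays exponentially and has integral $1$. So $f\to e^{-i\pi/4}\exp(-e^{-i\pi/4}Y)$ and $\int Yf\to e^{i\pi/4}$. Therefore, uniformly on $\mathbb D$,
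\[
\mathcal F(c)=R(0)(c-c_2)+o(\ell_1)\qquad\text{as }k_*\to\infty .
\]
Fix $k_*$ large. By Rouch\'e's theorem, $\mathcal F$ has a zero inside $\mathbb D$. Also $|\mathcal F|\gtrsim k$ on $\pa\mathbb D$.\smallskip

\underline{A point of the spectrum.} We claim that, for small $\e$ and all such $k$, the spectrum of $\cL_k$ meets $-ik\mathbb D$. Suppose that this fails along a sequence $\e\to0$. Fix $\varphi\in C_c^\infty(1,2)$ with $\int\varphi=1$. For $c\in\mathbb D$, solve \eqref{res} with $g=0$ and with the source $k\varphi$ added to the third equation. The wall amplitude $\al(c)=iP(0)/(\nu\om_b'(0))$ of this solution is analytic in $c$.

Take any sequence $c\in\pa\mathbb D$, and multiply the solution by the number $\tau>0$ that makes $\mathfrak N+\tau=1$. Then \eqref{regime} holds with $c_0=0$, and $k\to0$, $\m_0\approx k$. The source changes the earlier arguments in only two places. It adds $\tau k\varphi$ to \eqref{e2}, and it adds a term $O(\m|\varphi|)$ to \eqref{Xeq}. So Sections 3, 4 and \ref{sec:limit} apply, with outer cutoffs supported in $y>2$. In \eqref{match} the pressure gains the term $\tau k$, and \eqref{disp} becomes
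\[
\tau\big(\al(c)\mathcal F(c)+k\big)=o(k).
\]
If $\tau\to0$ along a subsequence, then $\tau\al(c)\to0$. The inviscid limit then vanishes, and Lemma \ref{lem:zero} gives $\mathfrak N+\tau\to0$, which is impossible. So $\tau\gtrsim1$.

It follows that the analytic function $1+\al\mathcal F/k$ tends to zero uniformly on $\pa\mathbb D$. But it equals $1$ at the zero of $\mathcal F$. This contradicts the maximum principle and proves the claim.

Consequently $\|e^{t\cL_k}\|\ge e^{c_*\e^{1/2}t}$ for all $k$ in an interval. In the original variables, this is Theorem \ref{thm:sub}.\qed

\end{document}
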